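\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,vmargin=3.5cm,hmargin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{open}{Open Question}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\oex}{\mathrm{oe}}
\newcommand{\eps}{\varepsilon}
\title{\bf The collapse transition of self-avoiding polygons on random quadrangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the phase diagram of the self-interacting self-avoiding polygon on a Boltzmann quadrangulation. A third-order collapse transition occurs when the weight of a contact equals $5/3$. At this $\theta$-point the two sides of the polygon are coded in the limit by independent $3/2$-stable excursions, as for $\mathrm{SLE}_6$ on the Brownian sphere. Beyond it, and for the supercritical polygon, they are coded by independent Brownian excursions, as for $\mathrm{SLE}_8$ on $\sqrt2$-Liouville quantum gravity. Using pruning and a strong coupling, we prove that the quadrangulation carrying a polygon of length $2N$ has diameter $N^{1/2+o(1)}$, $N^{1/3+o(1)}$ or $N^{1/d+o(1)}$ according to the phase, where $d$ is the dimension of $\sqrt2$-Liouville quantum gravity.
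\end{abstract}

\section*{Introduction}

The standard model of a polymer in a poor solvent is a self-avoiding walk that gains a factor $\omega$ for each contact with itself. In two dimensions it is expected to collapse at some value $\omega_\theta$, see \cite{dH}. The predicted scaling limit is $\mathrm{SLE}_{8/3}$ below $\omega_\theta$ and the percolation interface $\mathrm{SLE}_6$ at $\omega_\theta$ \cite{DS}. Above $\omega_\theta$ the walk should be dense. So should the ordinary walk at supercritical fugacity, for which Smirnov conjectured the limit $\mathrm{SLE}_8$ \cite{Smi,DKY}. To our knowledge these predictions are open on Euclidean lattices.

On random quadrangulations, the critical walk without interaction is well understood. Curien and Miermont \cite{CM} unzipped it into a simple boundary, which they studied by pruning a general boundary coded by a treed bridge. Caraceni and Curien \cite{CC} proved that it is diffusive, and Gwynne and Miller \cite{GMa} proved its convergence to $\mathrm{SLE}_{8/3}$. In this paper we apply the method of \cite{CM} to the rest of the phase diagram.

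\medskip
Let $N\ge2$ and $\ell=2N-1$. Consider a finite planar quadrangulation $q$ with a \emph{polygon} $\gamma$, that is, a cycle through distinct vertices $\gamma_0,\dots,\gamma_\ell$ which starts with the root edge. A \emph{contact} is an edge outside $\gamma$ with both ends on $\gamma$. We give $(q,\gamma)$ the weight
\[ g^{|q|}\,\omega^{\#\text{contacts}},\qquad 0<g\le 1/12,\quad 0<\omega<4, \]
where $|q|$ is the number of faces. Let $Z_N$ be the total weight, and let $(Q_N,\gamma)$ be sampled proportionally to it. The value $g=1/12$ is critical for quadrangulations. Taking $g<1/12$ raises the fugacity per step at which polygons become long, and this is how the supercritical walk appears on a random lattice \cite{DK}. The bound $\omega<4$ is due to multiple edges, which make $Z_N$ infinite when $g=1/12$ and $\omega\ge4$.

There are three phases, with the following exponents.
\begin{center}
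\begin{tabular}{l|l|ccc}
phase & parameters & $\alpha$ & $\beta$ & $\nu$\\ \hline
extended & $g=1/12$ and $\omega<5/3$ & $5/2$ & $2$ & $1/2$\\
$\theta$-point & $g=1/12$ and $\omega=5/3$ & $5/3$ & $4/3$ & $1/3$\\
dense & $g<1/12$ or $\omega>5/3$ & $3/2$ & $1$ & $1/d$
\end{tabular}
\end{center}
Here $d\in[3.55,3.64]$ is the dimension of $\sqrt2$-Liouville quantum gravity (LQG), see \cite{DG,GP}.

\begin{theorem}[Phase diagram]\label{t1}
There are positive constants $\mu,c,c'$, depending on $(g,\omega)$, such that
\[ Z_N\sim c\,\mu^{2N}N^{-2\alpha}\qquad\text{and}\qquad E|Q_N|\sim c'N^{\beta}. \]
Let $g=1/12$. Then $\mu=18/(3-\omega)^2$ for $\omega\le5/3$, while for $\omega\ge5/3$
\[ \mu=\frac{9(3+4h-h^2)^2}{8h^3(3-h)^2},\qquad\text{where } h\in(0,1] \text{ solves }\ \omega=\frac{2(6-h)}{3+4h-h^2}. \]
The function $\omega\mapsto\mu$ is analytic except at $5/3$, where it is $C^2$ but not $C^3$.
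\end{theorem}

To describe the shape of the polygon, let $L_i$ be the length of the shortest path from $\gamma_0$ to $\gamma_i$ that visits vertices of $\gamma$ in increasing order and uses only edges of $\gamma$ and contacts lying to its left. This path is the left \emph{frontier} of $\gamma_0,\dots,\gamma_i$. Define $R_i$ in the same way on the right.

\begin{theorem}[Scaling limits]\label{t2}
The processes $L$ and $R$ are independent and have the same law. As $N\to\infty$:
\begin{itemize}
\item[(i)] In the extended phase, $\ell^{-1}L_{\lfloor \ell t\rfloor}\to mt$ in probability for $t\in[0,1)$, where $m=\frac{3(5-3\omega)}{5(3-\omega)}$. Moreover $L$ makes one step of size $-(m+o(1))\ell$.
\item[(ii)] At the $\theta$-point, $(\ell^{-2/3}L_{\ell-\lfloor \ell t\rfloor})_{t\le1}$ converges in law, for the Skorokhod topology, to a positive multiple of the normalized excursion of the $3/2$-stable process with no negative jumps.
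\item[(iii)] In the dense phase, $(\ell^{-1/2}L_{\lfloor \ell t\rfloor})_{t\le1}$ converges in law to a positive multiple of the normalized Brownian excursion.
\end{itemize}
\end{theorem}

Two independent Brownian excursions code the $\sqrt2$-LQG sphere decorated by a space-filling $\mathrm{SLE}_8$ \cite{DMS,MS}. At the $\theta$-point we also show that the jumps carry independent Brownian disks (Proposition \ref{disks}), and such data code an $\mathrm{SLE}_6$ loop on the Brownian sphere \cite{DMS,ACSW}. Theorem \ref{t2} therefore confirms both predictions on random quadrangulations in the mating-of-trees sense. We do not prove Gromov--Hausdorff or conformal convergence. We do, however, identify the metric exponent in every phase.

\begin{theorem}[Diameter]\label{t3}
We have $\log\diam(Q_N)/\log N\to\nu$ in probability. In the dense phase the same holds for $\diam(\gamma)$, the largest distance in $Q_N$ between two vertices of $\gamma$.
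\end{theorem}

The closest earlier works on these phases come from physics. Duplantier and Kostov \cite{DK} computed the exponents of dilute and dense polymers on random lattices. Dalley \cite{Dal} solved an interacting polymer on a random lattice through a two-matrix model and found a third-order collapse transition, so Theorem \ref{t1} is a counterpart of his result. Theorems \ref{t2} and \ref{t3} are the main contributions. The trichotomy for a tree of blocks that lies behind them is familiar from percolation hulls \cite{CK} and block-weighted maps \cite{FS}. The idea of comparing distances through a strong coupling of coding walks is due to Gwynne, Holden and Sun \cite{GHS}.

\medskip
Section 1 cuts the map into blocks and proves Theorem \ref{t1}. Section 2 codes the blocks by a random walk and proves Theorem \ref{t2}. In Section 3 we measure the blocks by pruning, which gives Theorem \ref{t3} outside the dense phase. Section 4 treats the dense phase, and Section 5 lists some questions. We write $\oex(x)$ for any quantity bounded by $C\exp(-x^c)$. The constants $C,c>0$ may depend on $g$, $\omega$ and a small parameter $\eps>0$.

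\section{Polygons, discs and blocks}

\subsection{Definitions}

A \emph{disc} is a rooted quadrangulation with a simple boundary and at least one inner face. A \emph{chord} is an inner edge with both ends on the boundary. A \emph{block} is a disc with no chord. For a block $b$, let $|b|$ be its number of inner faces and $k(b)$ its perimeter minus one.

Cutting the sphere along $\gamma$ gives two discs of perimeter $2N$, which we root at the edge $\gamma_\ell\gamma_0$. The contacts become their chords. Hence $Z_N=D_N^2$, where $D_N$ is the sum of $g^{\#\text{faces}}\omega^{\#\text{chords}}$ over discs of perimeter $2N$. Up to a reflection, the two discs are independent and identically distributed.

Cutting a disc along all its chords gives blocks arranged in a plane tree. The root of the tree is the block containing the root edge. Each of the $k(b)$ non-root sides of a block $b$ is either a boundary edge of the disc or the root edge of a child block. Conversely, every such tree of blocks glues into a disc, whose chords are exactly the glued edges. Set
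\[ B(v)=\sum_b g^{|b|}v^{k(b)},\qquad B^\bullet(v)=\sum_b |b|g^{|b|}v^{k(b)},\qquad V(u)=u+\omega\sum_{N\ge1}D_Nu^{2N-1}. \]
Let $V^\bullet$ be the series $V$ with an extra factor for the number of faces. Decomposing at the root block, and then at the block containing a marked face, gives
\begin{equation}\label{eqV}
V=u+\omega B(V),\qquad V^\bullet=\omega B^\bullet(V)\,V'.
\end{equation}

\subsection{Enumeration}

Let $W(z)$ and $\widetilde W(z)$ count rooted quadrangulations with a general and a simple boundary, with weight $g^nz^p$ for $n$ inner faces and perimeter $2p$. Both include the vertex map and the one-edge map. Put $S=(1-\sqrt{1-12g})/(6g)$ and $a=(S-1)/3\in(0,1/3]$. By \cite{BG}, see also \cite[Section 1.2]{CM},
\begin{equation}\label{eqW}
\widetilde W(zW^2)=W,\qquad W=(1+r^2)(1-ar^2)\quad\text{where}\quad zS=\frac{r^2}{(1+r^2)^2}.
\end{equation}
When $\omega=1$ the series $V$ equals $T(t)=(\widetilde W(t^2)-1)/t$.

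\begin{lemma}\label{l1}
The series $B$ is algebraic and $B'(0)\le1/4$. Let $v_*$ be its radius of convergence.
\begin{itemize}
\item[(i)] For $g<1/12$, the radius $v_*$ is continuous in $g$, and $B'(v)\to\infty$ as $v\uparrow v_*$.
\item[(ii)] For $g=1/12$, we have $v_*=1/\sqrt2$ and $B(v_*)=1/(3\sqrt2)$. The series $B^\bullet$ is algebraic with radius $v_*$, and as $v\uparrow v_*$
\[ 3/5-B'(v)\sim c\,(v_*-v)^{1/2},\qquad B^\bullet(v)\sim c'(v_*-v)^{-1/2}. \]
\end{itemize}
\end{lemma}

\begin{proof}
Set $t=\sqrt z\,W$ and $v=T(t)=(W-1)/t$. By \eqref{eqW}, and by \eqref{eqV} with $\omega=1$,
\begin{equation}\label{par}
t=\frac{r(1-ar^2)}{\sqrt S},\qquad v=\sqrt S\Big(r-\frac{ar}{1-ar^2}\Big),\qquad B(v)=v-t.
\end{equation}
With $w=ar^2$ we get
\[ \frac{dt}{dr}=\frac{1-3w}{\sqrt S},\qquad \frac{dv}{dr}=\sqrt S\Big(1-\frac{a(1+w)}{(1-w)^2}\Big). \]
Let $r_*$ be the first positive zero of $dv/dr$. By Pringsheim's theorem, $B$ converges on $[0,v(r_*))$ and is given there by \eqref{par}.

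If $a<1/3$, then $w>1/3$ at $r_*$. So $dt/dr<0$ at $r_*$, and $B'=1-dt/dv\to\infty$. This gives (i), with $v_*=v(r_*)$.

If $a=1/3$, then $r_*=1$ and
\begin{equation}\label{Bp}
B'(v)=1-\frac{(3-r^2)^2}{2(6-r^2)}.
\end{equation}
Thus $B'(0)=1/4$, which bounds $B'(0)$ for smaller $g$ too. As $r\uparrow1$, the difference $v_*-v$ is of order $(1-r)^2$ and $3/5-B'(v)$ is of order $1-r$.

It remains to treat $B^\bullet$ at $g=1/12$. A map counted by $g^nz^p$ has $n+p+1$ vertices. The pointed maps of perimeter $2p$ have total weight $\binom{2p}p2^p$, by the bijection recalled in Section \ref{tb}. Hence $W^\bullet=(1-8z)^{-1/2}-W-zW'$, where bullets again denote marking a face. Differentiating \eqref{eqW} gives
\[ \widetilde W^\bullet(t^2)=\frac{WW^\bullet}{W+2zW'}, \]
and \eqref{eqV} gives $\widetilde W^\bullet(t^2)/t=B^\bullet(v)T'(t)$. At $r=1$, that is at $z=1/8$, the quantities $W$, $W'$ and $T'$ are finite and positive. Since $\sqrt{1-8z}=(1-r^2)/(1+r^2)$, the claim follows.
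\end{proof}

\subsection{Proof of Theorem \ref{t1}}

The function $\psi(v)=v-\omega B(v)$ is strictly concave on $[0,v_*]$, and $\psi'(0)>0$. Let $v_0$ be its maximizer, and set $u_c=\psi(v_0)$ and $\mu=u_c^{-2}$. By Lemma \ref{l1}, $v_0<v_*$ exactly in the dense phase. As $v\uparrow v_0$,
\begin{equation}\label{psi}
u_c-\psi(v)=\begin{cases}
(1-3\omega/5)(v_0-v)+(c+o(1))(v_0-v)^{3/2}&\text{if } v_0=v_*,\\
(c+o(1))(v_0-v)^2&\text{if } v_0<v_*.
\end{cases}
\end{equation}

By \eqref{eqV}, $V$ is the inverse of $\psi$. So $V$ is algebraic, has radius $u_c$, and satisfies $V(u_c)=v_0$. If $|u|=u_c$ and $u\neq\pm u_c$, then $|V(u)|<v_0$, because the coefficients of $u$ and $u^3$ are positive. In that case $|\omega B'(V(u))|<1$, and $V$ is analytic at $u$.

Inverting \eqref{psi} shows that the leading singular term of $V$ is a multiple of $(u_c-u)^{\alpha-1}$. By \eqref{eqV} and Lemma \ref{l1}, that of $V^\bullet$ has exponent $-1/2$, $-2/3$ and $-1/2$ in the three phases. In the dense phase we use here that $B^\bullet$ converges beyond $v_0$, which for $g<1/12$ follows from the continuity of $v_*$. The transfer theorem \cite[Chapter VI]{FSe}, applied in the variable $u^2$, now gives $D_N\sim c\mu^NN^{-\alpha}$ and the estimate on $E|Q_N|$.

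Let $g=1/12$. For $\omega\le5/3$ we have $u_c=\psi(v_*)=(3-\omega)/(3\sqrt2)$. For $\omega\ge5/3$, solving $\omega B'(v_0)=1$ with \eqref{par}, \eqref{Bp} and $h=r^2$ gives the stated formula. Both expressions are analytic near $5/3$. Finally $du_c/d\omega=-B(v_0)$, and $B(v_*)-B(v_0)$ is of order $(\omega-5/3)^2$ as $\omega\downarrow5/3$. So the two expressions agree to second order and no further.\qed

\section{Random walk representation}

\subsection{Packets}

We rebuild the left disc along $\gamma$. At step $i$ we first append the edge $\gamma_{i-1}\gamma_i$ to the frontier. We then go through the blocks whose root edge joins an earlier vertex to $\gamma_i$, from the innermost to the outermost. Each such block $b$ is glued along the last $k(b)$ edges of the frontier, and its root edge replaces them. The list $(b_1,\dots,b_j)$ of these blocks, which may be empty, is the $i$th \emph{packet}.

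Chords do not cross. So the path obtained after step $i$ is the shortest increasing path to $\gamma_i$, and its length is $L_i$. The increment of a packet is $\xi=1-\sum_{h\le j}(k(b_h)-1)$. We will often use the following observation:
\begin{equation}\label{keep}
\text{step $i$ leaves the first $L_i-1$ edges of the frontier unchanged.}
\end{equation}
A sequence of $\ell$ packets codes a disc if and only if it lies in
\[ \mathcal E_\ell=\{L_i\ge1\text{ for }1\le i\le\ell,\ \ L_\ell=1\}. \]

Set $\pi_0=u_c/v_0$ and $\pi(b)=\omega g^{|b|}v_0^{k(b)-1}$, so that $\pi_0+\sum_b\pi(b)=1$. A \emph{random packet} equals $(b_1,\dots,b_j)$ with probability $\pi_0\prod_h\pi(b_h)$. It consists of a geometric number of i.i.d.\ blocks, and
\begin{equation}\label{lap}
E[e^{\lambda\xi}]=u_c/\psi(v_0e^{-\lambda}),\qquad\lambda\ge0.
\end{equation}

\begin{proposition}\label{pk}
Each side of $(Q_N,\gamma)$ is coded by $\ell$ i.i.d.\ random packets conditioned on $\mathcal E_\ell$. For unconditioned packets,
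\[ P(\mathcal E_\ell)=\ell^{-1}P(L_\ell=1)\sim cN^{-\alpha}. \]
\end{proposition}

\begin{proof}
The blocks of a disc satisfy $\sum_b(k(b)-1)=\ell-1$, and there is one more block than there are chords. The probability of a given disc is therefore $\omega u_c^\ell/v_0$ times its weight. Summing over discs gives $P(\mathcal E_\ell)=\omega u_c^\ell D_N/v_0$. The first equality is the cycle lemma, which applies because $\xi\le1$.
\end{proof}

In particular, an event of probability $\oex(N)$ for i.i.d.\ packets also has probability $\oex(N)$ for $(Q_N,\gamma)$. For example, outside such an event no packet holds more than $N^\eps$ blocks.

\subsection{Proof of Theorem \ref{t2}}

In the dense phase, \eqref{psi} and \eqref{lap} show that $\xi$ is centered and has exponential moments. In the other two phases they give
\[ E[e^{\lambda\xi}]=1+m\lambda+(c+o(1))\lambda^{3/2},\qquad m=\frac{v_*(1-3\omega/5)}{u_c}=\frac{3(5-3\omega)}{5(3-\omega)}. \]
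In those two phases $P(\xi<-x)\sim cx^{-3/2}$, by \cite[Theorem 8.1.6]{BGT}. Gnedenko's local limit theorem then gives
\begin{equation}\label{llt}
\sup_xP(L_j=x)\le Cj^{-2/3}.
\end{equation}

Suppose that $\xi$ is centered. The reversed walk $(L_{\ell-i}-1)_i$ has i.i.d.\ steps bounded below by $-1$, and $\mathcal E_\ell$ says that it first hits $-1$ at time $\ell$. Such a walk converges after rescaling to the normalized excursion of its limiting stable process. This is proved in \cite[Proposition 4.3]{Duq} from the local limit theorem and the Vervaat transform, and the span $2$ of our steps only changes a constant in the local limit theorem. Points (ii) and (iii) follow.

In the extended phase, call a step \emph{big} if $\xi<-\ell^{0.95}$. By \eqref{llt},
\[ P(L_\ell=1\text{ and at least two steps are big})\le C\ell^2\,\ell^{-2.85}\,\ell^{-2/3}=o(\ell^{-3/2}). \]
This is negligible compared with $P(L_\ell=1)$. The number of big steps is invariant under cyclic shifts, so given $\mathcal E_\ell$ there is at most one big step with high probability.

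By Bernstein's inequality, outside an event of probability $\oex(N)$ the other steps up to time $i$ sum to $mi+o(\ell)$, uniformly in $i\le\ell$. Since $L_\ell=1$, there is a big step, and its size is $-(m+o(1))\ell$. Since $L$ stays positive, this step occurs at time $(1-o(1))\ell$. This proves (i).\qed

\subsection{Brownian disks}

\begin{proposition}\label{disks}
Let $g=1/12$ and $1<\omega\le5/3$. Mark each contact independently with probability $1-1/\omega$, and cut $Q_N$ into pieces along $\gamma$ and the marked contacts. Then Theorem \ref{t2} holds, with other constants, for the frontiers built from marked contacts only. Each macroscopic downward step is due to a single piece. Jointly with the frontiers, these pieces converge to free Brownian disks once distances are divided by the square root of their perimeters. These disks are independent of each other and of the limiting frontiers.
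\end{proposition}

\begin{proof}
A marked configuration has weight $g^{|q|}(\omega-1)^{\#\text{marked}}$. The previous arguments thus apply with arbitrary discs in place of blocks, with $\omega-1$ in place of $\omega$, and with $T(t)-t$ in place of $B$. The function $\psi$ becomes $t-(\omega-1)(T(t)-t)$. At its radius $t_*=\sqrt2/3$, \eqref{Bp} gives $5/2-T'(t)\sim c\sqrt{t_*-t}$. So the new function has an expansion of the same form as \eqref{psi}, with linear coefficient $(5-3\omega)/2$, and the proof of Theorem \ref{t2} is unchanged.

By \eqref{llt}, the conditional probability that some packet holds two pieces of perimeter at least $\ell^{0.65}$ is at most
\[ C\ell\cdot\ell^{-1.95}\cdot\ell^{-2/3}/P(L_\ell=1)\longrightarrow0. \]
With high probability no packet holds more than $\ell^{0.01}$ pieces, so macroscopic steps come from single pieces.

Given the tree, the pieces are independent quadrangulations with simple boundaries of prescribed lengths, sampled with weight $12^{-\#\text{faces}}$. As the perimeter tends to infinity, such a quadrangulation converges after rescaling to the free Brownian disk, in the Gromov--Hausdorff--Prokhorov--uniform topology \cite{GMb}.
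\end{proof}

\section{Pruning}

In this section $g=1/12$. We prove estimates for general boundaries, where treed bridges are available, and prune twice to reach the blocks. The \emph{depth} of a quadrangulation with a boundary is the largest distance from a vertex to the boundary.

\subsection{Treed bridges}\label{tb}

We use the bijection of \cite{BG} in the form given in \cite[Section 2.3]{CM}. It codes a rooted quadrangulation with $n$ inner faces, a general boundary of length $2p$ and a distinguished vertex $\rho$. The code is a bridge of $2p$ steps $\pm1$, with a labeled tree grafted at each of its $p$ down-steps. The trees have $n$ edges in total. Labels change by at most $1$ along tree edges, and each root carries the current value of the bridge.

The vertices of the map other than $\rho$ are those of the trees. Each corner is joined to its \emph{successor}, the next corner in contour order whose label is smaller by one, or to $\rho$ if there is none. Up to an additive constant, labels are distances to $\rho$. The labels along the boundary read the bridge, and the vertex at a down-step is the root of the corresponding tree.

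Under the weight $12^{-n}$, the bridge is uniform and the trees are independent critical geometric Galton--Watson trees with uniform label increments. The total mass is $\binom{2p}p2^p$. Let $P_p$ be the resulting law of the map.

Let $\mathsf Q$ be the unpointed quadrangulation with a general boundary sampled with probability $\frac34\,12^{-n}8^{-p}$, where $\frac34=1/W(1/8)$. For a set $A$ of maps of perimeter $2p$,
\begin{equation}\label{point}
P(\mathsf Q\in A)\le E\big[(|\mathsf Q|+p+1)\mathbf 1_{\mathsf Q\in A}\big]\le Cp^{-1/2}P_p(A).
\end{equation}

\begin{lemma}\label{l2}
For every $\eps>0$:
\begin{itemize}
\item[(i)] $P(|\partial\mathsf Q|\ge x)\le Cx^{-3/2}$ and $P(|\mathsf Q|\ge x)\le Cx^{-3/4}$;
\item[(ii)] $P(\diam\mathsf Q\ge x,\ |\partial\mathsf Q|\le x^{2-\eps},\ |\mathsf Q|\le x^{4-\eps})=\oex(x)$;
\item[(iii)] $P(|\partial\mathsf Q|=2p,\ \depth\mathsf Q<s)\le C\exp(-cp/s^2)$ for all integers $p,s\ge1$.
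\end{itemize}
\end{lemma}

\begin{proof}
(i) The first bound follows from $W(z)=((1-8z)^{3/2}-1+12z)/(24z^2)$. By \eqref{point} and Markov's inequality,
\[ P(|\mathsf Q|\ge x)\le P(|\partial\mathsf Q|\ge\sqrt x)+Cx^{-1}\sum_{p\le\sqrt x}p^{-1/2}\le Cx^{-3/4}. \]

(ii) We work under $P_p$ with $2p\le x^{2-\eps}$. By Hoeffding's inequality and union bounds, each of the following statements fails with probability $\oex(x)$.
\begin{itemize}
\item The bridge stays in $[-x/20,x/20]$.
\item Every tree with at most $x^{4-\eps}$ edges has height at most $x^{2-\eps/4}$. (Its contour is a simple random walk run for at most $2x^{4-\eps}$ steps.)
\item In each such tree, all labels are within $x/20$ of the root label.
\end{itemize}
If all three hold and the size is at most $x^{4-\eps}$, then every vertex is within $x/5+1$ of $\rho$. We conclude with \eqref{point}.

(iii) Fix a tree with root label $x_0$, and let $H$ be the set of its vertices with label larger than $x_0$. We claim that every edge of the map leaving $H$ ends at label $x_0$.

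Labels drop by at most one from a corner to the next. So the successor of a corner in $H$ is found before the contour leaves the tree, and it lies in $H$ unless its label is $x_0$. Now consider a corner whose successor is in $H$. All corners between the two have labels larger than $x_0$. The root corners of the tree are therefore not among them, and the first corner is in $H$ as well. This proves the claim.

Next, $H$ contains no boundary vertex. Starting from such a vertex, we could follow the boundary upwards to the next down-step. By the claim we would stay in $H$, yet we would arrive at the root of a tree.

Hence a vertex of the tree with label $x_0+s$ is at distance at least $s$ from the boundary. Each tree contains such a vertex with probability $2/((s+1)(s+2))$ by \cite{BDG}, independently of the others. We conclude with \eqref{point}.
\end{proof}

\subsection{The size of the blocks}

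Let $\Lambda$ be the finite measure on blocks given by $\Lambda(b)=12^{-|b|}v_*^{k(b)}$. Since $v_0\le v_*$, we have $\pi\le C\Lambda$.

\begin{proposition}\label{blocks}
For every $\eps\in(0,1/10)$:
\begin{itemize}
\item[(a)] $\Lambda(\diam b\ge x)\le Cx^{-3+\eps}$;
\item[(b)] $\Lambda(\diam b\ge x,\ k(b)\le x^{2-\eps},\ |b|\le x^{4-\eps})=\oex(x)$;
\item[(c)] $\Lambda(k(b)=k,\ \depth b\le k^{1/2-\eps})=\oex(k)$.
\end{itemize}
\end{proposition}

\begin{proof}
Prune $\mathsf Q$ at the pinch points of its boundary, and keep the component of the root edge. If this component is a disc, prune it along its chords and keep the root block.

The first pruning gives each boundary edge of the component the weight $8^{-1/2}W(1/8)=t_*$. The second gives each non-root side of the block the weight $T(t_*)=v_*$. So the root block equals $b$ with probability $\frac34t_*\Lambda(b)$. Given this event, $\mathsf Q$ is obtained from $b$ by attaching i.i.d.\ parts along its $k(b)$ non-root sides, and an independent copy of $\mathsf Q$ at one vertex.

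Each part is attached along an edge or at a vertex, so $b$ is isometrically embedded in $\mathsf Q$. The boundary vertices of $b$ lie on $\partial\mathsf Q$. Thus $\depth\mathsf Q$ is the maximum of $\depth b$ and the depths of the parts.

By Lemma \ref{l2} (i) and (ii), $P(\diam\mathsf Q\ge x)\le Cx^{-3+\eps}$. This proves (a). Taking $b$ to be a single square shows that the perimeter, size and depth of a part obey the same tail bounds as those of $\mathsf Q$.

For (b), note that the perimeter of a part has a finite mean and its size has a finite moment of order $2/3$. Suppose that $k(b)\le x^{2-\eps}$, that $|b|\le x^{4-\eps}$ and that $x$ is large. Then with conditional probability at least $1/2$ we have $|\partial\mathsf Q|\le x^{2-\eps/2}$ and $|\mathsf Q|\le|b|+x^3\le x^{4-\eps/2}$. Now apply Lemma \ref{l2} (ii).

For (c), when $k$ is large, all parts have depth at most $k^{2/5}$ with conditional probability at least $1/2$. On this event $|\partial\mathsf Q|\ge k$ and $\depth\mathsf Q\le k^{1/2-\eps}$. Now sum Lemma \ref{l2} (iii) over $p\ge k/2$.
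\end{proof}

With high probability $|Q_N|\le N^{\beta+\eps}$, by Theorem \ref{t1}. Likewise, all blocks satisfy $k(b)\le N^{\beta/2+\eps}$, by Theorem \ref{t2} or, in the extended phase, because $k(b)\le\ell$. Propositions \ref{pk} and \ref{blocks} (b) then show that, in all three phases with $g=1/12$,
\begin{equation}\label{maxb}
\max_b\diam b\le N^{\beta/4+\eps}\qquad\text{with high probability.}
\end{equation}

\subsection{Proof of Theorem \ref{t3} outside the dense phase}

In these two phases $\nu=\beta/4$.

\medskip
\textsc{Lower bound.} By Theorem \ref{t2}, with high probability some step of $L$ is below $-N^{\beta/2-\eps}$. Its packet holds at most $N^\eps$ blocks, so one of them has $k(b)\ge N^{\beta/2-2\eps}$. By Propositions \ref{pk} and \ref{blocks} (c), this block contains a vertex at distance at least $k(b)^{1/2-\eps}$ from its boundary. Gluing the rest of the map does not change that distance.

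\medskip
\textsc{Ancestors.} By \eqref{maxb}, it remains to bound the distance from $\gamma_0$ to $\gamma_i$. It is at most the sum of the diameters of the blocks that are ancestors of the edge $\gamma_{i-1}\gamma_i$ in the left tree.

By \eqref{keep}, after step $j\ge i$ this edge lies behind the frontier edge of rank $\min_{[i,j]}L$. Its ancestors therefore belong to packet $i$ or to the \emph{ladder packets}, namely those $j>i$ with $L_j\le\min_{[i,j-1]}L$.

Let $\mathsf w$ be the sum of the diameters of the blocks in a packet. By \eqref{maxb}, with high probability every packet satisfies $\mathsf w\le M:=N^{\nu+2\eps}$. By Proposition \ref{pk} and a union bound over $i$, it suffices to prove the following for i.i.d.\ packets and $i=0$: outside an event of probability $\oex(N)$, the sum of $\mathsf w\wedge M$ over the ladder packets up to time $\ell$ is at most $N^{\nu+4\eps}$.

\medskip
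\textsc{Ladder packets.} Let $\tau=\min\{j\ge1:L_j\le0\}$. In the extended phase $P(\tau=\infty)>0$. So there are at most $N^\eps$ ladder packets outside an event of probability $\oex(N)$, and we are done.

At the $\theta$-point, the ballot theorem gives $P(\tau>j)=E[L_j^+]/j\ge cj^{-1/3}$. So there are at most $N^{1/3+\eps}$ ladder packets up to time $\ell$, outside an event of probability $\oex(N)$.

The ladder packets are i.i.d.\ copies of packet $\tau$. By time reversal, the expected number of visits to a height $h\ge0$ before $\tau$ equals the probability that $L$ hits $h$, which is at most $1$. Hence, for every set $A$ of packets,
\[ P(\text{packet }\tau\in A)\le\sum_{h\ge0}P(A,\ \xi\le-h)\le E\big[(1+|\xi|)\mathbf 1_A\big]. \]
For a random packet, $|\xi|$ has all moments of order less than $3/2$. By Proposition \ref{blocks} (a), $\mathsf w$ has all moments of order less than $3$. H\"older's inequality then gives $E[\mathsf w^{1-\eps}]<\infty$ for a ladder packet.

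So the sum of $\mathsf w\wedge M$ over $N^{1/3+\eps}$ ladder packets has mean at most $CN^{1/3+\eps}M^\eps\le N^{1/3+2\eps}$. Its terms are bounded by $M$. By Chernoff's bound it exceeds $N^{1/3+4\eps}$ with probability $\oex(N)$.\qed

\section{The dense phase}

A \emph{tree-weighted map} $\mathfrak m$ with $n$ edges is a uniform rooted planar map with $n$ edges equipped with a spanning tree. We use two results about it.

First, Mullin's bijection \cite{Mul,Ber} codes it by a uniform nearest-neighbor walk $(X,Y)$ of $2n$ steps in $\mathbb Z_+^2$, from the origin to the origin. Times correspond to corners. The coordinates $X$ and $Y$ are the contour functions of the spanning tree and of its dual.

Second, Gwynne and Pfeffer \cite{GP} proved that for all $\eps,A>0$,
\begin{equation}\label{gp}
P\big(\diam\mathfrak m\notin[n^{1/d-\eps},n^{1/d+\eps}]\big)=O(n^{-A}).
\end{equation}
As in pruning, an estimate of this strength survives any conditioning of polynomial probability.

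\begin{proof}[Proof of Theorem \ref{t3} in the dense phase]
For a function $f$ on an interval of integers, set $\delta_f(i,j)=f_i+f_j-2\min_{[i,j]}f$. For two such functions and $y>0$, let $\Delta_y(f,f')$ be the diameter of the graph that joins $i$ and $j$ whenever $\delta_f(i,j)\le y$ or $\delta_{f'}(i,j)\le y$. Changing $f$ by at most $\eta$ in supremum norm changes $\delta_f$ by at most $4\eta$.

\medskip
\textsc{The polygon.} Let $y_0=N^\eps$. Since $\xi$ has exponential moments, outside an event of probability $\oex(N)$ all steps of $L$ and $R$ satisfy $|\xi|\le y_0-3$. Then every block has perimeter at most $y_0$. We claim that on this event, for every $y>0$,
\begin{equation}\label{cmp1}
y_0^{-1}\Delta_{y_0}(L,R)\le\diam(\gamma)\le(y+2)\,\Delta_y(L,R).
\end{equation}

Let $i<j$ and $h=\min_{[i,j]}L$. By \eqref{keep}, the frontiers at times $i$ and $j$ share their first $(h-1)^+$ edges. So $\gamma_i$ and $\gamma_j$ are at distance at most $\delta_L(i,j)+2$. The same holds for $R$, which gives the upper bound.

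Conversely, suppose that a left contact or an edge of $\gamma$ joins $\gamma_i$ to $\gamma_j$, with $i<j$. Then $L>L_i$ strictly between times $i$ and $j$, and $L_i-|\xi_j|\le L_j\le L_i+1$. Hence $\delta_L(i,j)\le y_0$, and similarly on the right. A path of $Q_N$ between vertices of $\gamma$ is made of such edges and of excursions inside blocks. Each excursion can be replaced by at most $y_0$ such edges along the boundary of its block. This gives the lower bound.

\medskip
\textsc{The tree-weighted map.} Let $F$ be the largest face degree of $\mathfrak m$. For two corners, $\delta_X$ is the distance in the spanning tree between their vertices, and $\delta_Y$ is the distance in the dual tree between their faces. Every edge joins two corners of a common face. Therefore
\begin{equation}\label{cmp2}
\Delta_1(X,Y)\le2\diam\mathfrak m+1,\qquad \diam\mathfrak m\le(y+1)F\,\Delta_y(X,Y).
\end{equation}
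The corners of a face are successive visits of $Y$ to one level, during which $Y$ does not go below that level. An unconditioned walk steps down with probability $1/4$ at each visit, and it is an excursion with probability of order $n^{-3}$. Thus $P(F>n^\eps)=\oex(n)$.

Call $\mathfrak m$ \emph{bad} if $F>n^\eps$ or if the event in \eqref{gp} occurs.

\medskip
\textsc{Coupling.} Now let $L$ and $R$ be independent unconditioned walks with step $\xi$, and set $\kappa=(2\operatorname{Var}\xi)^{-1/2}$. Let $(X,Y)$ be an unconditioned simple random walk on $\mathbb Z^2$. The walks $X+Y$ and $X-Y$ are independent. Applying the Koml\'os--Major--Tusn\'ady theorem \cite{KMT} to each of the four one-dimensional walks, we couple $(\kappa L,\kappa R)$ and $(X,Y)$ with the same planar Brownian motion.

Fix $A>3$. For $K$ large enough and $\eta=\lceil K\log N\rceil$, with probability $1-O(N^{-A})$,
\begin{equation}\label{kmt}
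\max_{i\le\ell}\ |\kappa L_i-X_i|\vee|\kappa R_i-Y_i|\le\eta/2.
\end{equation}

Let $\mathcal E$ be the event that both $L$ and $R$ satisfy $\mathcal E_\ell$. Its probability is of order $N^{-3}$. If $\mathcal E$ and \eqref{kmt} hold and $N$ is large, then $X,Y\ge-\eta$ up to time $\ell$, and $|X_\ell|,|Y_\ell|\le\eta$.

Insert $\eta$ east steps and $\eta$ north steps before $(X,Y)$. After it, add the west steps and then the south steps needed to return to the origin. The result $(X^*,Y^*)$ is a walk in $\mathbb Z_+^2$ of some length $2n\in[\ell,\ell+6\eta]$. It codes a map $\mathfrak m$ with a spanning tree.

Any given walk arises in this way with probability at most $4^{-\ell}\le4^{6\eta}4^{-2n}$. The factor $4^{6\eta}$ is polynomial in $N$. So by \eqref{gp}, the probability of producing a bad map is $O(N^{-A})$.

\medskip
\textsc{Conclusion.} Extend $L$ and $R$ as constants over the added times. This does not change $\Delta_y(L,R)$. Then $\kappa L$ and $\kappa R$ are within $2\eta$ of $X^*$ and $Y^*$, so
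\[ \Delta_{(1+8\eta)/\kappa}(L,R)\le\Delta_1(X^*,Y^*),\qquad \Delta_{\kappa y_0+8\eta}(X^*,Y^*)\le\Delta_{y_0}(L,R). \]
If $\mathfrak m$ is not bad, \eqref{cmp1} and \eqref{cmp2} give
\[ cN^{-3\eps}\diam\mathfrak m\le\diam(\gamma)\le C\log N\cdot\diam\mathfrak m. \]
Dividing the error probabilities by $P(\mathcal E)$, we find that $\diam(\gamma)$ lies between $N^{1/d-5\eps}$ and $N^{1/d+5\eps}$ with probability $1-O(N^{3-A})$.

Finally, $\diam(\gamma)\le\diam(Q_N)\le\diam(\gamma)+2\max_b\diam b$. If $g=1/12$, the maximum is at most $N^{1/4+\eps}$ with high probability by \eqref{maxb}, and $1/4<1/d$. If $g<1/12$, Lemma \ref{l1} (i) shows that $B(v_0)$ stays finite for a slightly larger $g$. Then $|b|$ has exponential moments under $\pi$, and the maximum is at most $N^\eps$ with high probability.
\end{proof}

\section{Comments, questions}

Theorem \ref{t1} also covers open walks. The zipper of \cite{CM} turns a quadrangulation with a self-avoiding walk of length $N$ starting with the root edge into a single disc, and it turns contacts into chords. The partition function of these walks is therefore $D_N\sim c\mu^NN^{-\alpha}$. For $g=1/12$ and $\omega=1$ we recover the annealed connective constant $9/2$ of \cite{CC}.

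Outside the dense phase, our lower bound on $\diam(Q_N)$ uses vertices far from the polygon. For the polygon itself, Theorem \ref{t3} gives only an upper bound.

\begin{open}
At the $\theta$-point, is $\diam(\gamma)=N^{1/3+o(1)}$?
\end{open}

For tree-weighted maps, convergence to $\sqrt2$-LQG under discrete conformal embeddings has recently been established \cite{Hol,HY}. The coupling of Section 4 distorts distances by unbounded factors, so we cannot transfer convergence results through it.

\begin{open}
Does $(Q_N,\gamma)$ converge, as a metric space with a curve or under a discrete conformal embedding, to $\mathrm{SLE}_6$ on the Brownian sphere at the $\theta$-point, and to $\mathrm{SLE}_8$ on the $\sqrt2$-LQG sphere in the dense phase?
\end{open}

\end{document}
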